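\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,esint,fullpage,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\id}{Id}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\expec}[1]{\left\langle #1 \right\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\begin{document}

\title{De Giorgi--Nash--Moser theory for finite difference equations without a maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{Abstract.}
We study scalar finite difference equations in divergence form on $\Z^d$ whose coefficients are bounded, of finite range and coercive, but otherwise arbitrary. In general these equations violate the maximum principle and their heat kernels change sign. We show that the theory of De Giorgi, Nash and Moser holds nevertheless, in every dimension and for every ellipticity ratio. We prove H\"older continuity, Gaussian bounds on the heat kernel, positivity of the Green's function at large distances, a Harnack inequality with an unavoidable exponentially small remainder, and a maximum principle up to a constant factor. As applications, we obtain the annealed Green's function estimates expected by Ben-Artzi, Marahrens and Neukamm, covariance bounds for convex gradient models, and uniform H\"older bounds for finite elements on quasi-uniform meshes without an angle condition. We also show that the last result fails on graded meshes.

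\tableofcontents

\section{Introduction}

We are interested in the regularity of real-valued solutions to the finite difference equation
\begin{equation}\label{eq:ell}
 \nabla^*(a\nabla u)=0
\end{equation}
on subsets of $\Z^d$, $d\ge2$, and to its parabolic counterpart
\begin{equation}\label{eq:par}
 \partial_tu+\nabla^*(a(t)\nabla u)=0.
\end{equation}
The model case is a field of possibly non-symmetric matrices with
\begin{equation}\label{eq:pointwise}
 v\cdot a(x)v\ge\lambda|v|^2,\qquad |a(x)v|\le|v|\qquad\text{for all }v\in\R^d,\ x\in\Z^d.
\end{equation}
A larger class is introduced in Section~\ref{S:frame}.

If every $a(x)$ is diagonal, then \eqref{eq:ell} says that $u(x)$ is a weighted mean of the neighboring values, and the classical regularity theory carries over to the lattice. Off-diagonal entries destroy this structure. Take $d=2$ and the constant matrix
\begin{equation}\label{eq:example}
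 a=\frac19\begin{pmatrix}5&4\\4&5\end{pmatrix}.
\end{equation}
The heat kernel between $0$ and $e_1-e_2$ equals $-\frac49t+O(t^2)$, and $u(x)=2^{x_1-x_2}$ is a positive solution of \eqref{eq:ell} on all of $\Z^2$. So the maximum principle and the Harnack inequality both fail.

For this reason Ben-Artzi, Marahrens and Neukamm \cite{BMN}, in their work on the corrector of stochastic homogenization, treat \eqref{eq:ell} by methods suited to elliptic systems. Systems in dimension $d\ge3$ can have unbounded solutions \cite{DG68}. The question is therefore whether \eqref{eq:ell} can be as singular as a system, or whether it always has the regularity of a scalar equation. We prove that the second alternative holds. No randomness, symmetry or smallness of the contrast is needed. Informally, the results are as follows.
\smallskip

{\bf The first result} is the theorem of De Giorgi and Nash. Solutions of \eqref{eq:ell} in a cube $B_{2R}$ satisfy
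\[
 |u(x)-u(y)|\le C\Big(\frac{|x-y|}{R}\Big)^{\alpha}\Big(\fint_{B_{2R}}u^2\Big)^{\frac12}\qquad\text{for }x,y\in B_R,
\]
and similarly for \eqref{eq:par}.
\smallskip

{\bf The second result} is a Gaussian upper bound on the modulus of the heat kernel, with a matching lower bound on the diffusive scale. In particular, for $d\ge3$ the Green's function is positive and comparable to $|x-y|^{2-d}$ once $|x-y|$ exceeds a constant.
\smallskip

{\bf The third and fourth results} recover the two principles that fail for \eqref{eq:example}. Non-negative solutions obey
\[
 \max_{B_R}u\le C\min_{B_R}u+Ce^{-cR}\max_{B_{4R}}u.
\]
In a domain $D$ with thick complement, of any size, all solutions obey $\max_D|u|\le C\sup_{\Z^d\setminus D}|u|$.
\medskip

{\bf Applications and relation to stochastic homogenization.}
The two-scale expansion in \cite[Section~5.1]{BMN} is conditional on a decay estimate for the annealed Green's function, which the authors expect to hold for all stationary ergodic coefficients. We prove it with the optimal exponent and without ergodicity. We also treat convex lattice energies $\sum V(\nabla u)$ in which $V$ is not a sum of functions of single partial derivatives. Finally, a finite element scheme on a quasi-uniform mesh can be rewritten as an equation of our class. This gives mesh-independent H\"older bounds and a weak maximum principle for merely bounded coefficients and any polynomial degree.
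\medskip

{\bf Previous results and novelty of the paper.}
The continuum theory is due to De Giorgi \cite{DG57}, Nash \cite{Nash}, Moser \cite{Moser61,Moser64} and Aronson \cite{Aronson}. Lattice versions for generators of Markov chains were established by Stroock and Zheng \cite{SZ} and Delmotte \cite{Delmotte}, with extensions to time-dependent \cite{GOS} and non-symmetric \cite{DK} rates. For piecewise affine finite elements, H\"older bounds were proved by Aguilera and Caffarelli \cite{AC} and by Diening, Scharle and S\"uli \cite{DSS} under angle conditions on the mesh. All these works use that the off-diagonal entries of the operator have a sign.

Without a sign condition, energy methods give H\"older continuity for elliptic equations in $d=2$, and perturbation arguments apply at small contrast, see e.g.\ \cite{CS}. For random coefficients one has regularity above a random scale \cite{AS,GNO}, moment bounds on the Green's function under mixing assumptions \cite{BG}, and annealed bounds for stationary systems on $\R^d$ \cite{CGO}. To our knowledge, Theorems~\ref{T1}--\ref{T4} are the first estimates of this kind that hold for every coefficient field satisfying \eqref{eq:pointwise}, in all dimensions and at all contrasts.

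The proofs use known tools. The iteration by compactness follows Avellaneda and Lin \cite{AL}, and the passage to the limit in the energy density is the div-curl argument of Murat and Tartar \cite{MT}. For $H$-convergence of difference operators see \cite{PR}. Our starting observation is that these tools need no periodicity or stationarity here. Every scaling limit of solutions solves \emph{some} scalar equation on $\R^d$, and the continuum theory is uniform over all such equations. The Harnack inequality and the maximum principle require a further argument, because compactness alone leaves errors that cannot be summed over scales.
\medskip

{\bf Relation to random walks.}
As pointed out in \cite{BMN}, the semigroup generated by $\nabla^*(a\nabla)$ is in general not Markovian. We show that a suitable time average of it is the transition matrix of a Markov chain with long jumps, see Corollary~\ref{C1}(c).
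\medskip

{\bf Outline of the paper.}
Section~\ref{S:main} states the results and explains the strategy. The proofs are in Section~\ref{S:proofs} and the applications in Section~\ref{S:app}.

\section{Main results and sketch of proof}\label{S:main}
\subsection{General framework}\label{S:frame}

{\bf Discrete derivatives and cubes.}
We write $\nabla_iu(x)=u(x+e_i)-u(x)$ and $\nabla^*g(x)=\sum_i(g_i(x-e_i)-g_i(x))$, so that $\nabla^*$ is the adjoint of $\nabla$. For points of $\Z^d$, $|x|$ is the maximum norm. We set
\[
 B_R(x)=\{y\in\Z^d:|y-x|\le R\},\qquad Q_R(t,x)=(t-R^2,t]\times B_R(x),
\]
and omit the center if it is the origin. Averages are denoted by $\fint$, and $\|\cdot\|$ is the $\ell^2$- or $L^2$-norm.
\medskip

{\bf Coefficients.} Fix $\lambda>0$ and an integer $\rho\ge0$.
\begin{definition}\label{D:coef}
A \emph{coefficient} is a family of real $d\times d$ matrices $a(x,y)$, $x,y\in\Z^d$, with $|a(x,y)|\le1$ and $a(x,y)=0$ for $|x-y|>\rho$. It acts on vector fields by $(ag)(x)=\sum_ya(x,y)g(y)$, and we write $L=\nabla^*a\nabla$. We call $a$ \emph{elliptic on} $D\subset\Z^d$ if
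\begin{equation}\label{eq:coercive}
 \sum_{\Z^d}\nabla v\cdot a\nabla v\ge\lambda\|\nabla v\|^2\qquad\text{for all $v$ with finite support in $D$.}
\end{equation}
\end{definition}
The fields \eqref{eq:pointwise} have $\rho=0$. More generally, consider a sum over $x$ of uniformly bounded bilinear forms, each depending only on differences of values within a fixed distance of $x$. Writing these differences as sums of gradients along lattice paths shows that the sum is a constant multiple of $\sum\nabla v\cdot a\nabla u$ for some coefficient $a$. Thus the class contains conductances of both signs and higher-order schemes, as long as the total energy is coercive.

Time-dependent coefficients are measurable in $t$ and satisfy the assumptions for each $t$. Solutions of \eqref{eq:par} are absolutely continuous in $t$. If $a(t)$ is elliptic on $\Z^d$, the \emph{heat kernel} $p(t,\cdot,y)$ is the $\ell^2$-solution of \eqref{eq:par} with initial datum $\delta_y$ at time $0$, and
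\[
 G_T(x,y)=\int_0^\infty e^{-t/T}p(t,x,y)\,dt .
\]
For time-independent $a$ this is the Green's function of $\frac1T+L$.

Unless stated otherwise, the positive constants $c,C,\alpha$ depend only on $d,\lambda,\rho$. We set $R_0=20(\rho+1)$.

\subsection{Main results}

\begin{theorem}[H\"older continuity]\label{T1}
Let $R\ge R_0$, let $a(t)$ be elliptic on $B_{2R}$, and let $u$ solve \eqref{eq:par} in $Q_{2R}$. Put $U=(\fint_{Q_{2R}}u^2)^{1/2}$. Then for all $(t,x),(t',x')\in Q_R$,
\[
 |u(t,x)|\le CU,\qquad |u(t,x)-u(t',x')|\le C\Big(\frac{1+|x-x'|+|t-t'|^{1/2}}{R}\Big)^{\alpha}U .
\]
\end{theorem}

\begin{theorem}[Gaussian bounds]\label{T2}
Let $a(t)$ be elliptic on $\Z^d$. Then for all $t\ge0$ and $x,y\in\Z^d$,
\begin{equation}\label{eq:upper}
 |p(t,x,y)|\le C(1+t)^{-\frac d2}\exp\Big(-\frac{c\,|x-y|^2}{1+t+|x-y|}\Big).
\end{equation}
For every $M\ge1$ there is $t_M=t_M(d,\lambda,\rho,M)\ge1$ such that
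\begin{equation}\label{eq:lower}
 p(t,x,y)\ge c\,t^{-\frac d2}\exp\Big(-\frac{C|x-y|^2}{t}\Big)\qquad\text{if }t\ge t_M,\ |x-y|\le M\sqrt t .
\end{equation}
The constants $c,C$ do not depend on $M$.
\end{theorem}

\begin{corollary}\label{C1}
Let $a(t)$ be elliptic on $\Z^d$.
\begin{enumerate}[(a)]
\item We have $\sum_y|p(t,x,y)|\le C$ for all $t$ and $x$.
\item If $d\ge3$ and $1\le T\le\infty$, then
\begin{align*}
 |G_T(x,y)|&\le C(1+|x-y|)^{2-d}e^{-c|x-y|/\sqrt T}&&\text{for all }x,y,\\
 G_T(x,y)&\ge c\,|x-y|^{2-d}&&\text{if }C\le|x-y|\le\sqrt T .
\end{align*}
\item For every $s>0$ there is $t_0=t_0(d,\lambda,\rho,s)$ such that
$s\,t_0^s\int_{t_0}^\infty t^{-1-s}p(t,x,y)\,dt$
is a doubly stochastic matrix with strictly positive entries.
\end{enumerate}
\end{corollary}

The next two theorems concern time-independent coefficients.

\begin{theorem}[Harnack inequality]\label{T3}
Let $R\ge1$ and let $a$ be elliptic on $B_{4R}$. If $u\ge0$ and $Lu=0$ in $B_{4R}$, then
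\begin{equation}\label{eq:harnack}
 \max_{B_R}u\le C\min_{B_R}u+Ce^{-cR}\max_{B_{4R}}u .
\end{equation}
\end{theorem}

We say that $D\subset\Z^d$ has a \emph{$\gamma$-thick complement} if $|B_r(z)\setminus D|\ge\gamma|B_r(z)|$ for all $z\notin D$ and $r\ge1$. This holds for the lattice points in the dilates of a bounded Lipschitz domain, with $\gamma>0$ independent of the dilation factor.

\begin{theorem}[Maximum principle and global regularity]\label{T4}
Let $\ell\ge1$, let $D\subset B_\ell$ have a $\gamma$-thick complement, and let $a$ be elliptic on $D$.
\begin{enumerate}[(a)]
\item If $Lu=0$ in $D$, then $\max_D|u|\le C(d,\lambda,\rho,\gamma)\sup_{\Z^d\setminus D}|u|$.
\item Let $d<q\le\infty$. If $Lu=\nabla^*g$ in $D$ and $u=0$ outside $D$, then
\[
 |u(x)-u(y)|\le C\,\ell^{1-\frac dq}\Big(\frac{|x-y|}{\ell}\Big)^{\sigma}\|g\|_{\ell^q}\qquad\text{for all }x,y\in\Z^d,
\]
where $C$ and $\sigma>0$ depend only on $d,\lambda,\rho,\gamma,q$.
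\end{enumerate}
\end{theorem}

\begin{remark}\label{R1}
Subtracting the infimum and letting $R\uparrow\infty$ in \eqref{eq:harnack}, we see that a non-negative solution on $\Z^d$ with $u(x)=O(e^{c|x|/5})$ is constant. The solution $2^{x_1-x_2}$ for \eqref{eq:example} shows that an exponential growth condition is necessary, and that the remainder in \eqref{eq:harnack} is optimal up to the value of $c$. For the same coefficient, the constant in Theorem~\ref{T4}(a) exceeds $1$ already for $D=\{0\}$.
\end{remark}

\begin{remark}
Our constants come from a compactness argument and are not explicit. We do not know whether thickness is needed in Theorem~\ref{T4}(a), nor how far \eqref{eq:lower} extends beyond the diffusive scale.
\end{remark}

\subsection{Sketch of proof of Theorems~\ref{T1} and \ref{T2}}
The usual test functions $(u-k)_+$, $u^q$ and $\log u$ are not available, because the errors in the discrete chain rule have no sign. We avoid them altogether. Consider solutions on larger and larger cubes, with coefficients that may change arbitrarily along the sequence. After rescaling, the solutions converge to a function $u$ and the fluxes converge weakly to a field $J$. In Lemma~\ref{L:limit} we show that
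\[
 \partial_tu=\Div J,\qquad |\nabla u|^2+|J|^2\le C\,\nabla u\cdot J\quad\text{almost everywhere}.
\]
Hence $J=\bar a\nabla u$ for a uniformly elliptic matrix field $\bar a$, and $u$ is H\"older continuous by Nash's theorem. It follows that the mean oscillation of a lattice solution decays at every scale above some $R_1$. Since $R_1$ is the same for all coefficients, the remaining scales only cost a constant. Theorem~\ref{T2} follows by Davies' method and a second passage to the limit.

\subsection{Sketch of proof of Theorems~\ref{T3} and \ref{T4}}
Compactness gives the Harnack inequality with a remainder $\delta\max u$, where $\delta$ is small but fixed. We show that if the exact inequality fails at one point, at a fixed large scale, then it also fails at a nearby point where $u$ is much larger. Following this chain to the boundary shows that it can only fail where $u$ is exponentially small. After adding an exponentially small constant to $u$, the exact inequality holds at this scale, and it then propagates to all larger scales.

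For the maximum principle we apply Theorem~\ref{T3} to $\max u-u$ along a chain of shrinking cubes that leads from the maximum point to the boundary. The remainders are summable because they are exponential. So $u$ reaches half of its maximum within a bounded distance of the boundary, where a local estimate applies.

\section{Auxiliary results and proofs}\label{S:proofs}

We use four classical facts. Let $\bar a$ be a measurable symmetric matrix field with $\bar\lambda\le\bar a\le\bar\lambda^{-1}$. The constants below depend only on $d$ and $\bar\lambda$, and in (C4) also on $\gamma$.
\begin{enumerate}[(C1)]
\item There is $\alpha>0$ such that for $\theta\le\frac12$, every weak solution of $\partial_tu=\Div(\bar a\nabla u)$ in $(-1,0)\times(-1,1)^d$ has oscillation at most $C\theta^{2\alpha}\|u\|$ on $(-\theta^2,0)\times(-\theta,\theta)^d$, see \cite{Nash,Moser64}.
\item There is $H\ge1$ such that non-negative weak solutions of $\Div(\bar a\nabla u)=0$ in $(-2,2)^d$ satisfy $\sup u\le H\inf u$ on $[-1,1]^d$, see \cite{Moser61}.
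\item The fundamental solution $\Gamma(t,x;s,y)$ of $\partial_t-\Div\bar a\nabla$ represents all solutions of finite energy, is continuous for $s<t$, and satisfies Gaussian upper and lower bounds, see \cite{Aronson}.
\item There is $\beta>0$ with the following property. If a non-negative weak subsolution of the elliptic equation in $(-1,1)^d$ vanishes on at least a fraction $\gamma$ of each cube $(-r,r)^d$, $r<1$, then it is at most $C\theta^{2\beta}\|u\|$ on $(-\theta,\theta)^d$ for $\theta\le\frac12$. This is De Giorgi's oscillation lemma \cite{DG57}; it also follows from \cite[Theorems~8.17 and 8.18]{GT}.
\end{enumerate}

\subsection{Energy estimates}

\begin{lemma}\label{L:energy}
Let $a$ be elliptic on $D$ and let $\eta u$ be supported in $D$. Suppose that $\eta$ has finite support, or that $\eta$ is bounded and $u\in\ell^2$. With $\omega(x)=\osc_{B_{2\rho+2}(x)}\eta$ we have
\begin{equation}\label{eq:energy}
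 \sum\eta^2u\,Lu\ge\frac\lambda2\|\nabla(\eta u)\|^2-C\|\omega u\|^2 .
\end{equation}
\end{lemma}
\begin{proof}
Put $\delta(x)=\osc_{B_{\rho+1}(x)}\eta\cdot\max_{B_{\rho+1}(x)}|u|$, so that $\|\delta\|\le C\|\omega u\|$. For $|x-y|\le\rho$ and $x'\in B_{\rho+1}(x)$ we have
\begin{align*}
 \nabla_i(\eta^2u)(x)&=\eta(x)\nabla_i(\eta u)(x)+\eta(x+e_i)\,u(x+e_i)\nabla_i\eta(x),\\
 \eta(x')\nabla_ju(y)&=\nabla_j(\eta u)(y)+O(\delta(x)).
\end{align*}
Multiply the first line by $\nabla_ju(y)$ and use the second with $x'=x$ and $x'=x+e_i$. Summing against $a_{ij}(x,y)$ gives
\[
 \sum\nabla(\eta^2u)\cdot a\nabla u\ge\sum\nabla(\eta u)\cdot a\nabla(\eta u)-C\|\delta\|\big(\|\nabla(\eta u)\|+\|\delta\|\big).
\]
Now use \eqref{eq:coercive}, which extends to $\ell^2$ by density, and Young's inequality.
\end{proof}

Let $u$ solve \eqref{eq:par} in $Q_R$, where $R\ge R_0$ and $a(t)$ is elliptic on $B_R$. Test with $\eta^2u$, where $\eta$ is a space-time cut-off supported in $B_{3R/4}$. Lemma~\ref{L:energy} yields the Caccioppoli inequality
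\begin{equation}\label{eq:cacc}
 \sup_{-R^2/4<t\le0}\sum_{B_{R/2}}u^2+\int_{-R^2/4}^0\sum_{B_{R/2}}|\nabla u|^2\le\frac C{R^2}\int_{-R^2}^0\sum_{B_R}u^2 .
\end{equation}
The same holds if $a$ is elliptic on $D$, the equation holds in $B_R\cap D$, and $u=0$ on $B_R\setminus D$.

\subsection{Scaling limits of solutions}

The following lemma is the basis of all four theorems.

\begin{lemma}\label{L:limit}
There is $\bar\lambda=\bar\lambda(d,\lambda,\rho)>0$ with the following property. Let $I$ be an open interval, $O\subset\R^d$ an open set, and $\e_n\downarrow0$. Suppose that for every compact $O'\subset O$ and all large $n$, the coefficient $a_n(t)$ is elliptic on $\Z^d\cap\e_n^{-1}O'$ and $u_n$ solves the corresponding equation \eqref{eq:par} there, for $t\in\e_n^{-2}I$. Suppose that
\[
 \hat u_n(t,x)=u_n\big(t/\e_n^2,\lfloor x/\e_n\rfloor\big)
\]
is bounded in $L^2_{\rm loc}(I\times O)$. Then a subsequence of $\hat u_n$ converges in $L^2_{\rm loc}(I\times O)$ to a weak solution of $\partial_tu=\Div(\bar a\nabla u)$, where $\bar a$ is measurable and symmetric with $\bar\lambda\le\bar a\le\bar\lambda^{-1}$. If $u_n$ and $a_n$ do not depend on time, neither do $u$ and $\bar a$.
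\end{lemma}

\begin{proof}
We drop the hats, write $\e=\e_n$, and denote by $\nabla^\e$ the difference quotient of step $\e$. We let $a_n$ act on fields on $\R^d$ separately on each shifted lattice $x+\e\Z^d$, $x\in[0,\e)^d$. This operator is bounded on $L^2$ by $(2\rho+1)^d$. Integrating \eqref{eq:coercive} over the shifts and treating real and imaginary parts separately gives
\begin{equation}\label{eq:coercive2}
 \operatorname{Re}\int\overline{\nabla^\e v}\cdot a_n\nabla^\e v\ge\lambda\|\nabla^\e v\|^2
\end{equation}
for complex $v\in L^2$ supported in a fixed compact subset of $I\times O$ and $n$ large. With $J_n=a_n\nabla^\e u_n$ the equation reads $\partial_tu_n+\nabla^{\e*}J_n=0$.

\step{1} Compactness. By \eqref{eq:cacc} and a covering argument, $\nabla^\e u_n$ and $J_n$ are bounded in $L^2_{\rm loc}$. Hence the spatial mollification of $u_n$ at scale $\delta$ differs from $u_n$ by $O(\delta+\e)$ in $L^2_{\rm loc}$. For fixed $\delta$ this mollification is bounded in $H^1_{\rm loc}(I\times O)$, since the equation controls its time derivative. By Rellich's theorem, along a subsequence,
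\[
 u_n\to u,\qquad\nabla^\e u_n\rightharpoonup\nabla u,\qquad J_n\rightharpoonup J\qquad\text{in }L^2_{\rm loc},
\]
and $\partial_tu=\Div J$.

\step{2} Convergence of the energy density. Let $\varphi\in C_c^\infty(I\times O)$. Testing with $\varphi u_n$ gives
\[
 \int\varphi\,\nabla^\e u_n\cdot J_n=\frac12\int u_n^2\,\partial_t\varphi-\sum_j\int u_n(\cdot+\e e_j)\,\nabla^\e_j\varphi\,J_{n,j}.
\]
The right-hand side converges to $\int(\frac12u^2\partial_t\varphi-u\nabla\varphi\cdot J)$. Locally $u\in L^2_tH^1_x$ and $\partial_tu\in L^2_tH^{-1}_x$, so we may test the limit equation with $\varphi u$. We obtain
\begin{equation}\label{eq:divcurl}
 \int\varphi\,\nabla^\e u_n\cdot J_n\to\int\varphi\,\nabla u\cdot J .
\end{equation}

\step{3} Pointwise ellipticity. We claim that
\begin{equation}\label{eq:cone}
 |\nabla u|^2+|J|^2\le C\,\nabla u\cdot J\qquad\text{almost everywhere.}
\end{equation}
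Under \eqref{eq:pointwise} this follows at once from \eqref{eq:divcurl}. In general \eqref{eq:coercive2} has to be localized. We use an oscillating test function, as in the classical derivation of the Legendre--Hadamard condition.

Fix a real $\eta\in C_c^\infty(I\times O)$, $\xi\in\R^d$, $k>0$ and $m\in L^2_{\rm loc}(I)$. Put
\[
 \zeta=\eta\,e^{ik\xi\cdot x},\qquad v_n=\zeta\Big(u_n-m(t)-\xi\cdot x+\frac1{ik}\Big),\qquad w=u-m(t)-\xi\cdot x .
\]
Since $\frac1{ik}\nabla\zeta=\zeta\xi+\frac1{ik}e^{ik\xi\cdot x}\nabla\eta$, the product rule and Step~1 give, in $L^2$,
\[
 \nabla^\e v_n=\zeta\nabla^\e u_n+f+o(1),\qquad\text{where}\quad f=w\nabla\zeta+\frac1{ik}e^{ik\xi\cdot x}\nabla\eta .
\]
As $a_n$ has range $\rho\e$ and $\zeta$ is Lipschitz, $a_n(\zeta\nabla^\e u_n)=\zeta J_n+o(1)$ in $L^2$. In particular $\|\eta J_n\|\le C\|\eta\nabla^\e u_n\|+o(1)$. Moreover, \eqref{eq:coercive2} and Young's inequality yield
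\[
 \frac\lambda2\|\eta\nabla^\e u_n\|^2\le\int\eta^2\,\nabla^\e u_n\cdot J_n+C\|f\|^2+o(1).
\]
By \eqref{eq:divcurl} and weak lower semicontinuity,
\begin{equation}\label{eq:local}
 \int\eta^2\big(|\nabla u|^2+|J|^2\big)\le C\int\eta^2\,\nabla u\cdot J+C\|f\|^2 .
\end{equation}

Let $(t_0,x_0)$ be an $L^2$-Lebesgue point of $(\nabla u,J)$ and let $N\ge1$. We choose
\[
 \xi=\nabla u(t_0,x_0),\qquad k=\frac Nr,\qquad\eta(t,x)=\eta_1\Big(\frac{t-t_0}r,\frac{x-x_0}r\Big),
\]
where $\eta_1\in C_c^\infty((-1,1)^{d+1})$ is fixed with $\|\eta_1\|=1$. We choose $m(t)$ so that $w(t,\cdot)$ has mean zero on $x_0+(-r,r)^d$. By Poincar\'e's inequality in $x$, the integral of $w^2$ over the support of $\eta$ is $o(r^{d+3})$ as $r\downarrow0$. Since $|\nabla\zeta|\le C(1+N|\xi|)/r$, we get
\[
 \|f\|^2\le o(r^{d+1})+CN^{-2}r^{d+1}.
\]
Divide \eqref{eq:local} by $r^{d+1}$, and let first $r\downarrow0$ and then $N\uparrow\infty$. This proves \eqref{eq:cone}.

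\step{4} The limit coefficient. By \eqref{eq:cone} we have $|J|\le C|\nabla u|$ and $\nabla u\cdot J\ge c|\nabla u|^2$. Where $\nabla u=0$ set $\bar a=\id$. Elsewhere set
\begin{equation}\label{eq:abar}
 \bar a=\frac{J\otimes J}{\nabla u\cdot J}+\id-e\otimes e,\qquad e=\frac{\nabla u}{|\nabla u|}.
\end{equation}
Then $\bar a$ is symmetric and bounded, and $\bar a\nabla u=J$. For $v=se+v'$ with $v'\perp e$ we have $|s|\,J\cdot e\le|J\cdot v|+|J||v'|$. Therefore
\[
 |v|^2\le C\Big(\frac{(J\cdot v)^2}{|\nabla u|^2}+|v'|^2\Big)\le C\,v\cdot\bar av.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{T1}}
Let $\alpha$ be the exponent in (C1) for the constant $\bar\lambda$ of Lemma~\ref{L:limit}. For a given center, let $m_r$ be the mean of $u$ on the cylinder $Q_r$ and let $X(r)=(\fint_{Q_r}|u-m_r|^2)^{1/2}$.

\step{1} We claim that there are $\theta\in(0,\frac14)$ and $R_1\ge R_0$, depending only on $d,\lambda,\rho$, such that every solution in $Q_r$ satisfies
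\begin{equation}\label{eq:onestep}
 X(\theta r)\le\theta^\alpha X(r)\qquad\text{if }r\ge R_1.
\end{equation}
By (C1) we can fix $\theta$ so that continuum solutions with $\fint u^2\le1$ on the unit cylinder have oscillation at most $\frac12\theta^\alpha$ on the cylinder of size $\theta$. If no $R_1$ exists, there are $r_n\uparrow\infty$, coefficients $a_n$ and solutions $u_n$ in $Q_{r_n}$ with $\fint_{Q_{r_n}}u_n^2=1$ and $X_n(\theta r_n)>\theta^\alpha$. Here we used that constants are solutions.

Apply Lemma~\ref{L:limit} with $\e_n=1/r_n$. The bound on the supremum in \eqref{eq:cacc} shows that times near $0$ contribute uniformly little to the $L^2$-norm. So the convergence holds in $L^2((-\frac14,0)\times(-\frac13,\frac13)^d)$. The limit then has oscillation at least $\theta^\alpha$ on the cylinder of size $\theta$, a contradiction.

\step{2} Iteration. Take any center $(t,x)\in Q_R$. Iterating \eqref{eq:onestep}, and comparing volumes for the radii between $R_0$ and $R_1$, we get $X(r)\le C(r/R)^\alpha U$ for $R_0\le r\le R$. Also $|m_{r'}-m_r|\le CX(r)$ for $r/2\le r'\le r$, and \eqref{eq:cacc} gives $|u(t,x)-m_{R_0}|\le CX(R_0)$. Summing over dyadic radii,
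\begin{equation}\label{eq:campanato}
 |u(t,x)-m_r|\le C(r/R)^\alpha U\qquad\text{for }R_0\le r\le R.
\end{equation}
For $r=R$ this is the bound on $|u|$.

Given $(t',x')\in Q_R$ with $t'\le t$, put $r=R_0+|x-x'|+|t-t'|^{1/2}$. We may assume $2r\le R$, since otherwise the bound on $|u|$ suffices. As $Q_r(t',x')\subset Q_{2r}(t,x)$, the means over these two cylinders differ by at most $C(r/R)^\alpha U$. We conclude by \eqref{eq:campanato} at both points.\qed

\subsection{Proof of Theorem~\ref{T2} and Corollary~\ref{C1}}

\step{1} Upper bound. We follow Davies \cite{Davies}, in the form used for systems in \cite{HK}. Let $\psi$ be bounded with Lipschitz constant $\nu\le1$. For $\eta=e^\psi$ we have $\omega\le C\nu\eta$ in Lemma~\ref{L:energy}. Hence $\ell^2$-solutions satisfy
\begin{equation}\label{eq:davies}
 \frac d{dt}\|e^\psi u\|^2+\lambda\|\nabla(e^\psi u)\|^2\le C\nu^2\|e^\psi u\|^2 .
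\end{equation}
Let $P(t,s)$ be the solution operator from time $s$ to time $t$, and $\tau=t-s$. For $\tau\ge4R_0^2$ apply Theorem~\ref{T1} in $Q_{\sqrt\tau}(t,x)$, on which $\psi$ varies by at most $2\nu\sqrt\tau\le1+\nu^2\tau$. For smaller $\tau$ use $\ell^2\subset\ell^\infty$. Together with \eqref{eq:davies} this gives
\[
 \|e^\psi P(t,s)e^{-\psi}\|_{\ell^2\to\ell^\infty}\le C(1+\tau)^{-\frac d4}e^{C\nu^2\tau}.
\]
The transpose of $P(t,s)$ is the solution operator for the transposed and time-reversed coefficient, which is again elliptic. By duality the same bound holds from $\ell^1$ to $\ell^2$. Compose the two bounds at time $t/2$ and take $\psi=\nu\min\{|\cdot-y|,r\}$ with $r=|x-y|$. We obtain
\[
 |p(t,x,y)|\le C(1+t)^{-\frac d2}e^{C\nu^2t-\nu r}.
\]
The choice $\nu=cr/(1+t+r)$ with $c$ small proves \eqref{eq:upper}. In particular,
\begin{equation}\label{eq:upper2}
 |p(t,x,y)|\le C(1+t)^{-\frac d2}e^{-c|x-y|/\sqrt{1+t}}.
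\end{equation}
Since $L$ and its transpose annihilate constants, it follows that $\sum_xp=\sum_yp=1$.

\step{2} Lower bound. Consider any coefficients $a_n$ and times $t_n\uparrow\infty$. Apply Lemma~\ref{L:limit} on $(0,\infty)\times\R^d$ to $t_n^{d/2}p_n(\cdot,\cdot,0)$, with $\e_n=t_n^{-1/2}$. By \eqref{eq:upper2} and Theorem~\ref{T1}, a subsequence converges locally uniformly. The limit $u$ solves a continuum equation and satisfies
\[
 |u(s,x)|\le Cs^{-\frac d2}e^{-c|x|/\sqrt s},\qquad\int u(s,x)\,dx=1 .
\]
By the Caccioppoli inequality $u$ has finite energy on $[s,1]\times\R^d$ for each $s>0$. Extend $\bar a$ by $\id$ to negative times. Then (C3) gives
\[
 u(1,x)=\int\Gamma(1,x;s,y)\,u(s,y)\,dy\ \longrightarrow\ \Gamma(1,x;0,0)\qquad\text{as }s\downarrow0.
\]
Hence $u(1,x)\ge2c_*e^{-C_*|x|^2}$, where $c_*,C_*$ depend only on $d$ and $\bar\lambda$. If \eqref{eq:lower} with the constants $c_*,C_*$ failed for some $M$ at arbitrarily large times, then translating $y$ to $0$ would produce a sequence contradicting this bound.

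\step{3} Proof of Corollary~\ref{C1}. Part (a) follows from \eqref{eq:upper2}. Let $r=|x-y|$. The upper bound in (b) follows by integrating \eqref{eq:upper}, since for $T\ge1$
\[
 \frac tT+\frac{r^2}{1+t+r}\ge\frac{cr}{\sqrt T}-C .
\]
For the lower bound, \eqref{eq:upper2} gives $|p|\le Cr^{-d}$. So the times $t\le r^2/M^2$ contribute at most $CM^{-2}r^{2-d}$ in modulus. If $r^2\ge M^2t_M$, then $p>0$ at all later times, and for $r^2\le T$ the interval $[r^2,2r^2]$ contributes at least $cr^{2-d}$. It remains to fix $M$ large.

For (c) take $t_0=t_M$. Rows and columns sum to one by Step~1. If $r^2\le t_0$, the integrand is positive. Otherwise use $|p|\le C(s)\,t^{s+1}r^{-d-2s-2}$ for $t\ge1$. The times $t_0\le t\le r^2/M^2$ contribute at most $C(s)M^{-2}r^{-d-2s}$ to the integral. All later times contribute positively, and $[r^2,2r^2]$ contributes at least $c(s)r^{-d-2s}$. Again fix $M$ large.\qed

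\subsection{Proof of Theorem~\ref{T3}}
Let $H$ be the constant in (C2) and $\delta=(2H)^{-4}$. Write $M_r(x)=\max_{B_r(x)}u$.

\step{1} An approximate inequality. There is an integer $r_0=r_0(d,\lambda,\rho)$ such that
\begin{equation}\label{eq:approx}
 M_r(x)\le Hu(x)+\delta M_{2r}(x)
\end{equation}
whenever $r\ge r_0$, $a$ is elliptic on $B_{2r}(x)$, and $u$ is a non-negative solution there. Otherwise take counterexamples with $x=0$, $r_n\uparrow\infty$ and $M_{2r_n}(0)=1$. By Lemma~\ref{L:limit} and Theorem~\ref{T1}, a subsequence of the rescaled functions converges locally uniformly in $(-2,2)^d$. The limit is a non-negative solution with $\sup_{[-1,1]^d}u\ge Hu(0)+\delta$, which contradicts (C2).

\step{2} The exact inequality at scale $r_0$. We may assume $R\ge2r_0$, since otherwise \eqref{eq:harnack} holds for large $C$. Call $x$ \emph{bad} if $M_{r_0}(x)>2Hu(x)$. Let $x$ be bad with $B_{2r_0}(x)\subset B_{4R}$. Then \eqref{eq:approx} gives $M_{r_0}(x)\le2\delta M_{2r_0}(x)$. Choose $x'\in B_{r_0}(x)$ with $M_{r_0}(x')=M_{2r_0}(x)$. Then
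\[
 u(x')\le M_{r_0}(x)\le2\delta M_{r_0}(x')<\frac1{2H}M_{r_0}(x').
\]
So $x'$ is again bad, and $M_{r_0}$ has grown by a factor of at least $\frac1{2\delta}$. Starting in $B_{3R}$, we can repeat this $\lfloor R/r_0\rfloor-1$ times. Every bad point $x\in B_{3R}$ therefore satisfies
\[
 M_{r_0}(x)\le\kappa:=(2\delta)^{\lfloor R/r_0\rfloor-1}\max_{B_{4R}}u .
\]
Put $\tilde u=u+\kappa$ and define $\tilde M_r$ accordingly. Then $\tilde M_{r_0}\le2H\tilde u$ at all points of $B_{3R}$, bad or not.

\step{3} Propagation to larger scales. We show by induction that for $r=2^jr_0\le R/2$,
\begin{equation}\label{eq:induct}
 \tilde M_r\le2H\tilde u\qquad\text{on }B_{3R-3r}.
\end{equation}
Step~2 covers $j=0$. Assume \eqref{eq:induct} for $r$, with $2r\le R/2$, and let $x\in B_{3R-6r}$. Four applications of \eqref{eq:induct} give $\tilde M_{4r}(x)\le(2H)^4\tilde u(x)$. Now \eqref{eq:approx}, applied to $\tilde u$ at scale $2r$, yields
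\[
 \tilde M_{2r}(x)\le\big(H+\delta(2H)^4\big)\tilde u(x)\le2H\tilde u(x).
\]
This closes the induction. Finally take $r\in(R/4,R/2]$. Any two points of $B_R$ are joined within $B_R$ by eight steps of length at most $r$. Hence $\max_{B_R}\tilde u\le(2H)^8\min_{B_R}\tilde u$, which implies \eqref{eq:harnack}.\qed

\subsection{Proof of Theorem~\ref{T4}}
In this subsection constants may also depend on $\gamma$. We first prove decay at a boundary point.

\begin{lemma}\label{L:boundary}
There is $\beta\in(0,\alpha]$ with the following property. Let $D$ have a $\gamma$-thick complement, let $a$ be elliptic on $D$, and let $z\notin D$. If $Lu=0$ in $B_R(z)\cap D$ and $u=0$ on $B_R(z)\setminus D$, then
\[
 \fint_{B_r(z)}u^2\le C\Big(\frac rR\Big)^{2\beta}\fint_{B_R(z)}u^2\qquad\text{for }1\le r\le R.
\]
\end{lemma}
\begin{proof}
We argue as for Theorem~\ref{T1}, with (C4) in place of (C1). Consider sets $D_n\not\ni0$, radii $R_n\uparrow\infty$ and such functions $u_n$ with $\fint_{B_{R_n}}u_n^2=1$. It suffices to show that a subsequence of the rescaled functions converges in $L^2_{\rm loc}(O)$, $O=(-1,1)^d$, to a function $u$ whose positive and negative parts satisfy the hypotheses of (C4).

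By \eqref{eq:cacc}, a subsequence converges in $L^2_{\rm loc}(O)$ to some $u\in H^1_{\rm loc}(O)$. We may also assume that $R_n^{-1}(\Z^d\setminus D_n)$ converges locally in the Hausdorff sense to a closed set $Z\ni0$. Lemma~\ref{L:limit} shows that $\Div(\bar a\nabla u)=0$ in $O\setminus Z$. We put $\bar a=\id$ on $Z$.

By thickness and convergence in measure, $u$ vanishes on at least a fraction $\gamma$ of every cube in $O$ centered on $Z$. By Lebesgue's density theorem, $u=0$ and hence $\nabla u=0$ almost everywhere on $Z$. Cover the $\delta$-neighborhood of $Z$ by such cubes, of size comparable to $\delta$ and with bounded overlap. Poincar\'e's inequality gives, locally in $O$,
\[
 \frac1{\delta^2}\int_{\dist(\cdot,Z)<\delta}u^2\le C\int_{\dist(\cdot,Z)<C\delta}|\nabla u|^2\ \longrightarrow\ 0\qquad\text{as }\delta\downarrow0.
\]
Cutting off near $Z$, we deduce that $\varphi u\in H^1_0(O\setminus Z)$ for all $\varphi\in C_c^\infty(O)$. For $\varphi\ge0$ we may therefore test the equation with $\varphi\min\{u_\pm/\delta,1\}$. Letting $\delta\downarrow0$ shows that $u_\pm$ are subsolutions in all of $O$, as required.
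\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}(a)]
Let $|u|\le1$ outside $D$ and suppose that $M=\max_D|u|>1$. We may assume $u(x_0)=M$ for some $x_0\in D$.

\step{1} We claim that there is a constant $m_0$ such that $u(y)\ge M/2$ at some point $y$ within distance $m_0$ of a point $z\notin D$.

Let $z\notin D$ be closest to $x_0$, and let $n=|x_0-z|$. If $n\le m_0$ take $y=x_0$. Otherwise join $z=y_0$ to $x_0=y_n$ by a path with $|y_{m+1}-y_m|=1$. Then $\dist(y_m,\Z^d\setminus D)=m$. The function $v=M-u$ solves the equation in $D$ and satisfies $0\le v\le2M$ and $v(y_n)=0$.

Starting from $m_0\ge10$, set $m_{j+1}=\min\{n,m_j+\lfloor m_j/5\rfloor\}$. Theorem~\ref{T3} with center $y_{m_j}$ and $R=\lfloor m_j/5\rfloor$ gives
\[
 v(y_{m_j})\le Cv(y_{m_{j+1}})+Ce^{-cm_j}M .
\]
As long as $m_j<n$ we have $m_j\ge(1.1)^jm_0$. Hence
\[
 v(y_{m_0})\le M\sum_{j\ge0}C^{j+1}\exp\big(-c\,(1.1)^jm_0\big)\le\frac M2
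\]
if $m_0$ is large enough, independently of $n$.

\step{2} Conclusion. Let $R\ge m_0$. Define $u_1$ by $u_1=u$ on $B_R(z)\setminus D$, $u_1=0$ outside $B_R(z)$, and $Lu_1=0$ in $B_R(z)\cap D$. By \eqref{eq:coercive} this problem is uniquely solvable, and $|u_1|\le C(R)$. Lemma~\ref{L:boundary}, applied to $u-u_1$ with $r=m_0$, yields
\[
 \frac M2\le u(y)\le C(R)+Cm_0^{d/2}\Big(\frac{m_0}R\Big)^\beta\big(M+C(R)\big).
\]
Fix $R$ so that the factor in front of $M$ on the right is at most $\frac14$. Then $M\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}(b)]
Write $E_v(x,r)=\sum_{B_r(x)}|\nabla v|^2$. If $v=0$ outside $D$ and $Lv=0$ in $B_R(x)\cap D$, we claim that
\begin{equation}\label{eq:morrey}
 E_v(x,r)\le C(r/R)^{d-2+2\beta}E_v(x,R)\qquad\text{for }1\le r\le R.
\end{equation}
If $B_R(x)\subset D$, this follows from \eqref{eq:cacc}, Theorem~\ref{T1} and Poincar\'e's inequality. If $x\notin D$, it follows in the same way from Lemma~\ref{L:boundary}, with Poincar\'e's inequality for functions that vanish on a fraction $\gamma$ of the cube. For general $x$, use the first case up to the scale $\dist(x,\Z^d\setminus D)$, and above that scale the second case, centered at a nearest point outside $D$.

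Now let $R\le\ell$, and let $w$ be supported in $B_R(x)\cap D$ with $Lw=\nabla^*g$ there. By \eqref{eq:coercive} and H\"older's inequality, $\|\nabla w\|^2\le CR^{d-2d/q}\|g\|_{\ell^q}^2$. Take $\sigma=\min\{\beta/2,1-d/q\}$ and put $S=\ell^{1-d/q-\sigma}\|g\|_{\ell^q}$. Applying \eqref{eq:morrey} to $u-w$ gives
\[
 E_u(x,r)\le C(r/R)^{d-2+2\beta}E_u(x,R)+CR^{d-2+2\sigma}S^2\qquad\text{for }1\le r\le R\le\ell.
\]
The global energy estimate gives $E_u(x,\ell)\le C\ell^{d-2+2\sigma}S^2$. Since $\sigma<\beta$, iteration with a fixed small ratio $r/R$ yields $E_u(x,r)\le Cr^{d-2+2\sigma}S^2$ for all $r\ge1$. By Poincar\'e's inequality, the mean oscillation of $u$ on each cube of radius $r$ is at most $Cr^\sigma S$. Summation over dyadic radii, as in \eqref{eq:campanato}, completes the proof.
\end{proof}

\section{Applications}\label{S:app}

\subsection{Annealed Green's function estimates}

\begin{proposition}\label{P:annealed}
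Let $\expec{\cdot}$ be a shift-invariant probability measure on time-independent coefficients that are elliptic on $\Z^d$. Then for $d\ge2$ and $T\ge1$,
\[
 \expec{|\nabla_xG_T(x,0)|^2}^{\frac12}\le C(1+|x|)^{1-d},\qquad\expec{|\nabla_x\nabla_yG_T(x,0)|}\le C(1+|x|)^{-d}.
\]
The same holds for $T=\infty$, with the derivatives taken under the time integral.
\end{proposition}

In particular, hypothesis (c) of \cite[Section~5.1]{BMN} always holds with $\theta=d$. For diagonal coefficients the proposition is due to Delmotte and Deuschel \cite{DD}, see also \cite{MO}. For systems on $\R^d$, first-moment bounds are proved by a different method in \cite{CGO}. We follow \cite{DD}, with Theorem~\ref{T2} replacing the bounds for Markov chains.

\begin{proof}
Let $t\ge1$ and $w(x)=e^{c_1|x|/\sqrt t}$ with $c_1$ small. By \eqref{eq:upper2} we have $\|w\,p(s,\cdot,0)\|^2\le Ct^{-d/2}$ for $s\in[t/3,2t/3]$. Integrating \eqref{eq:davies} with truncations of $\psi=\log w$ gives, for every coefficient,
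\[
 \fint_{t/3}^{2t/3}\sum_xw(x)^2|\nabla_xp(s,x,0)|^2\,ds\le Ct^{-\frac d2-1}.
\]
After taking the expectation, shift invariance allows us to sum over the other variable instead. Thus for every $x$,
\begin{equation}\label{eq:swap}
 \fint_{t/3}^{2t/3}\Big\langle\sum_zw(x-z)^2|\nabla_xp(s,x,z)|^2\Big\rangle\,ds\le Ct^{-\frac d2-1}.
\end{equation}
By transposition the same holds with $\nabla_xp(s,z,x)$ in place of $\nabla_xp(s,x,z)$.

Now differentiate the identity $p(t,x,y)=\sum_zp(s,x,z)\,p(t-s,z,y)$, use $w(x)\le w(x-z)w(z)$, and apply the Cauchy--Schwarz inequality. Averaging over $s$, we obtain
\[
 w(x)\expec{|\nabla_xp(t,x,0)|^2}^{\frac12}\le Ct^{-\frac{d+1}2},\qquad w(x)\expec{|\nabla_x\nabla_yp(t,x,0)|}\le Ct^{-\frac d2-1}.
\]
In the first bound we used \eqref{eq:swap} for one factor and the deterministic bound on $\|w\,p\|$ for the other. In the second we used \eqref{eq:swap} for both. For $t\le1$, \eqref{eq:upper2} bounds both derivatives by $Ce^{-c|x|}$. Integration in $t$ finishes the proof.
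\end{proof}

\subsection{Convex gradient energies}
Let $V\in C^2(\R^d)$ with $\lambda\le D^2V\le1$. We do not assume that $D^2V$ is diagonal. The first part of the next statement is the lattice version of Hilbert's nineteenth problem. The second gives positive correlations at long distances for Gibbs measures that need not be ferromagnetic.

\begin{proposition}\label{P:convex}
\begin{enumerate}[(a)]
\item If $R\ge R_0$ and $\nabla^*DV(\nabla u)=0$ in $B_{2R+1}$, then for $x,y\in B_R$,
\[
 |\nabla u(x)-\nabla u(y)|\le C\Big(\frac{|x-y|}R\Big)^\alpha\Big(\fint_{B_{2R}}|\nabla u|^2\Big)^{\frac12}.
\]
\item Let $d\ge3$ and $1\le T<\infty$. Consider the probability measure on functions $\phi:(\Z/N\Z)^d\to\R$ with density proportional to $\exp(-\sum V(\nabla\phi)-\frac1{2T}\sum\phi^2)$. If $N$ is large enough depending on $T$, then
\[
 c\,|x|^{2-d}\le\operatorname{Cov}(\phi(x),\phi(0))\le C|x|^{2-d}\qquad\text{for }C\le|x|\le\sqrt T .
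\]
\end{enumerate}
\end{proposition}
\begin{proof}
For (a), note that $\nabla_ju$ solves \eqref{eq:ell} in $B_{2R}$ with $a=\int_0^1D^2V(\nabla u+s\nabla\nabla_ju)\,ds$, and apply Theorem~\ref{T1}.

For (b) we use the Helffer--Sj\"ostrand representation, see \cite{NS,GOS}. Let $\phi_t$ be the stationary Langevin dynamics of the measure. The covariance equals the time integral of the expectation of $\partial\phi_t(x)/\partial\phi_0(0)$. This derivative solves \eqref{eq:par} with $a(t)=D^2V(\nabla\phi_t)$ and an additional mass $\frac1T$. Extending $a(t)$ periodically to $\Z^d$, we get
\[
 \operatorname{Cov}(\phi(x),\phi(0))=\sum_{k\in\Z^d}\expec{G_T(x,Nk)}.
\]
Corollary~\ref{C1}(b) gives the two bounds for the term $k=0$. It also shows that the sum of the other terms tends to zero as $N\uparrow\infty$.
\end{proof}

\subsection{Finite elements without an angle condition}
Let $\Omega\subset\R^d$ be a bounded Lipschitz polytope, and let $A$ be a measurable matrix field on $\Omega$ satisfying \eqref{eq:pointwise}. Consider a conforming simplicial mesh that is \emph{quasi-uniform}: each simplex has diameter at most $h$ and contains a ball of radius $\kappa h$. Let $V_h$ be the space of continuous piecewise polynomials of degree at most $k$, and $V_h^0=V_h\cap H_0^1(\Omega)$. We study functions $u_h\in V_h$ with
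\begin{equation}\label{eq:fem}
 \int_\Omega\nabla v\cdot A\nabla u_h=\int_\Omega\nabla v\cdot F\qquad\text{for all }v\in V_h^0 .
\end{equation}

\begin{proposition}\label{P:fem}
Let $q>d$. There are $C,\sigma>0$, depending only on $\Omega,\lambda,\kappa,k,q$, such that solutions of \eqref{eq:fem} satisfy
\begin{align*}
 \|u_h\|_{C^{0,\sigma}(\overline\Omega)}&\le C\|F\|_{L^q(\Omega)}&&\text{if }u_h\in V_h^0,\\
 \|u_h\|_{L^\infty(\Omega)}&\le C\|u_h\|_{L^\infty(\partial\Omega)}&&\text{if }F=0 .
\end{align*}
\end{proposition}

On quasi-uniform meshes, the first bound removes the angle condition and the restriction $k=1$ from \cite{AC,DSS}. The second extends the weak maximum principle of Schatz \cite{Schatz} for the Laplacian to measurable coefficients.

\begin{proof}
We rescale so that $h$ is a constant, large enough for the interior of each simplex to contain at least as many lattice sites as the simplex has Lagrange nodes. Then there is an injective map $\iota$ from the nodes to $\Z^d$ that sends each node into the interior of a simplex containing it. For $U:\Z^d\to\R$ let $IU\in V_h$ have the nodal values $U\circ\iota$. Let $S$ be the set of sites in $\Omega$ outside the range of $\iota$, and put
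\begin{gather*}
 D=S\cup\iota(\{\text{interior nodes}\}),\\
 \mathcal E(U,W)=\int_\Omega\nabla IW\cdot A\nabla IU+\sum_{x\in S}(W-IW)(x)\,(U-IU)(x).
\end{gather*}
Since $I$ preserves constants, the contribution of each simplex and of each site depends only on differences of $U$ and $W$ within a bounded distance. By the remark after Definition~\ref{D:coef}, $\mathcal E$ is a constant multiple of the form associated with a coefficient $a$. In the same way $\int\nabla IW\cdot F=\sum\nabla W\cdot g$ with $\|g\|_{\ell^q}\le C\|F\|_{L^q}$.

We check that $a$ is elliptic on $D$. Let $U$ be supported in $D$, and extend $u=IU\in V_h^0$ by zero. By equivalence of norms on polynomials, the Lipschitz constant of $u$ near a site $x$ is bounded by the $L^2$-norm of $\nabla u$ on a fixed neighborhood of $x$. This bounds the differences $u(x+e_i)-u(x)$, and it bounds $(U-u)(x)$ on the range of $\iota$. On $S$ the difference $U-u$ is controlled by the second term of $\mathcal E$, and outside $\Omega$ it vanishes. Hence $\|\nabla U\|^2\le C\mathcal E(U,U)$.

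The complement of $D$ contains $\Z^d\setminus\Omega$, and each of its points lies within a bounded distance of $\R^d\setminus\Omega$. As $\Omega$ is Lipschitz, this complement is $\gamma$-thick with $\gamma$ independent of the mesh size.

Given a solution $u_h$, define $U$ by $U\circ\iota=u_h$ at the nodes, $U=u_h$ on $S$, and $U=0$ outside $\Omega$. Then $IU=u_h$, and $\mathcal E(U,W)=\sum\nabla W\cdot g$ for all $W$ supported in $D$. Outside $D$ we have $|U|\le\|u_h\|_{L^\infty(\partial\Omega)}$. So Theorem~\ref{T4} applies to $U$. Its bounds pass to $u_h$, because $|u_h|\le C\max|U|$ and $|\nabla u_h|\le C\max|\nabla U|$. Scaling back gives the assertion.
\end{proof}

The result of \cite{DSS} allows graded meshes, provided they are \emph{shape-regular}, meaning that the ratio of diameter to inradius is bounded. In that generality the angle condition cannot simply be dropped.

\begin{proposition}\label{P:counter}
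Let $d\ge3$, $\Omega=(-1,1)^d$ and $k=1$. There are a symmetric, bounded and uniformly elliptic $A$, a bounded $F$, and uniformly shape-regular meshes $\mathcal T_n$ for which the solutions $u_n$ of \eqref{eq:fem} with zero boundary values satisfy $\|u_n\|_{L^\infty}\to\infty$.
\end{proposition}
\begin{proof}
\step{1} A self-similar mesh. Triangulate $\partial\Omega$ and order the vertices. Over each boundary simplex $[v_1,\dots,v_d]$, split the shell $\Sigma=\overline\Omega\setminus\frac12\Omega$ into the simplices $[v_1,\dots,v_i,\frac12v_i,\dots,\frac12v_d]$, $1\le i\le d$. The dilates of this mesh by $2^j$, $j\in\Z$, form a conforming mesh $\mathcal T$ of $\R^d\setminus\{0\}$.

For $\mu>0$ let $W_\mu$ be the space of continuous piecewise affine functions on $\mathcal T$ with $v(x/2)=\mu v(x)$. Such functions are determined by their values at the vertices on $\partial\Omega$. Fix $1<\mu<2^{(d-2)/2}$, and choose $u\in W_\mu$ with distinct values in $(1,\mu)$ at these vertices. Then $u$ takes distinct values at all vertices of $\mathcal T$. It is unbounded near the origin and belongs to $H^1(\Omega)$. Put $\mu'=2^{d-2}/\mu$, so that $\mu'\ne\mu$.

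\step{2} A coefficient for which $u$ is discretely harmonic. We claim that there is a piecewise constant field $J$ on $\Sigma$ with
\[
 J\cdot\nabla u>0\ \text{ on every simplex},\qquad\int_\Sigma J\cdot\nabla\varphi=0\ \text{ for all }\varphi\in W_{\mu'}.
\]
The first condition defines an open convex cone and the second a linear subspace. If they were disjoint, separation would give $\varphi\in W_{\mu'}$ with $\nabla\varphi\not\equiv0$ and $\nabla\varphi=t_K\nabla u$ on each simplex $K\subset\Sigma$, for some numbers $t_K\ge0$. By scaling this holds on all of $\mathcal T$, with $t_{K/2}=t_K\mu'/\mu$. On a common face of two simplices the tangential gradient of $u$ is non-zero, so continuity of $\varphi$ forces the two factors to agree. Thus $t_K$ is constant. Since $\mu'\ne\mu$, it vanishes, a contradiction.

Define $A$ on $\Sigma$ by \eqref{eq:abar} and extend it by $A(x/2)=A(x)$. It takes finitely many symmetric positive definite values, and $J=A\nabla u$ satisfies $J(x/2)=2\mu J(x)$. Given a hat function $\psi$ of $\mathcal T$, put $\varphi=\sum_{j\in\Z}(\mu')^j\psi(2^j\cdot)\in W_{\mu'}$. Since $\mu\mu'=2^{d-2}$, a change of variables gives
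\begin{equation}\label{eq:harmonic}
 \int_{\R^d}\nabla\psi\cdot A\nabla u=\int_\Sigma J\cdot\nabla\varphi=0 .
\end{equation}

\step{3} Finite meshes. Let $\mathcal T_n$ agree with $\mathcal T$ on $\overline\Omega\setminus2^{-n}\Omega$, and fill $2^{-n}\Omega$ with the cones from the origin over its boundary simplices. These meshes are uniformly shape-regular. Let $b$ be the piecewise affine function that equals $u$ at the vertices on $\partial\Omega$ and vanishes at all others, and put $F=-A\nabla b$. Let $w_n$ be piecewise affine on $\mathcal T_n$, equal to $u$ outside $2^{-n}\Omega$ and zero at the origin. Then $w_n\to u$ in $H^1(\Omega)$.

By \eqref{eq:harmonic}, the residual $\int\nabla\psi\cdot A\nabla w_n$ vanishes for the hat functions $\psi$ of all interior vertices of $\mathcal T_n$, except for the boundedly many vertices $y$ in $2^{-n}\overline\Omega$. For those it is at most $C\mu^n2^{-n(d-2)}$ in modulus. For a test function $v$, Sobolev's inequality and equivalence of norms on a simplex give $|v(y)|\le C2^{n(d-2)/2}\|\nabla v\|$ at these vertices. The energy estimate therefore yields
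\[
 \|\nabla(u_n+b-w_n)\|\le C\big(\mu\,2^{-(d-2)/2}\big)^n\to0 .
\]
So $u_n\to u-b$ in $H^1(\Omega)$. As the limit is unbounded, $\|u_n\|_{L^\infty}\to\infty$.
\end{proof}

\end{document}
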